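# (Almost) Optimal Connectivity Preservers for Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Every undirected graph on $n$ nodes has a subgraph with $O(kn)$ edges that preserves all pairwise connectivities up to $k$. In a directed graph, the corresponding object is a *$k$-connectivity preserver*: a subgraph with the same strongly $i$-edge-connected components for every $i\le k$. Here the known lower bound is $kn$ edges, while the best upper bounds are $O(k4^k n\log n)$ and $O(\sqrt{k}\,n^{3/2})$ [Hoppenworth, Saranurak and Wang, FOCS 2025].

We close this gap up to a subpolynomial factor. For every $k$, every directed graph has a $k$-connectivity preserver with $k\cdot n^{1+o(1)}$ edges, and one can be found deterministically in polynomial time. For vertex-connectivity we obtain $k^3\cdot n^{1+o(1)}$ edges. The proof turns the reinforced pivot recursion in Trabelsi's All-Pairs Vertex Connectivity algorithm into a counting argument for directed cuts.

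## 1 Introduction

Sparse certificates are a basic tool for undirected connectivity. Nagamochi and Ibaraki [NI92] showed that $k$ forests suffice to preserve the connectivity of every pair of nodes up to the value $k$.

In a directed graph, the one-way flow values cannot be preserved by a sparse subgraph. A complete bipartite graph oriented from left to right needs all of its edges, even for $k=1$. The standard notion is therefore the two-way one. Let $\phi(s,t)$ be the maximum number of edge-disjoint paths from $s$ to $t$, and let
$$\lambda(s,t)=\min\{\phi(s,t),\phi(t,s)\}.$$
The classes of the relation $\lambda(s,t)\ge i$ are the strongly $i$-edge-connected components. A spanning subgraph $H$ of $G$ is a *$k$-connectivity preserver* if $\min\{\lambda_H(s,t),k\}=\min\{\lambda_G(s,t),k\}$ for all $s\neq t$. If $G$ is $k$-edge-connected, then every node must keep $k$ outgoing edges, so $kn$ edges can be necessary.

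> ***Q1**: Does every directed graph have a $k$-connectivity preserver with roughly $kn$ edges?*

The answer is known to be positive in some special cases. If the whole graph is $k$-edge-connected, Edmonds' branching theorem [Edm73] gives $2k(n-1)$ edges. Lovász [Lov73] showed that $k(n-1)$ edges preserve the flow values, up to $k$, from a single source. For $k=2$, Georgiadis, Italiano, Laura and Parotsidis [GILP16] gave preservers of linear size. The general case is harder because there may be $\Omega(n)$ components, and the paths that certify one component may pass through all the others.

One route to the general case is to preserve the strongly connected components under every set of fewer than $k$ edge failures. Chakraborty and Choudhary [CC20] obtained subquadratic size in this way for constant $k$, and Hoppenworth, Saranurak and Wang [HSW25] improved the bound to $O(k4^kn\log n)$. This route cannot resolve **Q1**, because such fault-tolerant subgraphs may need $\Omega(2^kn)$ edges [BCR18]. A second construction in [HSW25] avoids the exponential factor and has $O(\sqrt k\,n^{3/2})$ edges. To the best of our knowledge these are the best bounds known. Already for $k=\log n$, they leave a gap of about $\sqrt n$.

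### 1.1 A New Bound for Edge-Connectivity

Our main result answers **Q1** for all $k$, up to a subpolynomial factor. Throughout, $\psi(n)$ denotes a factor of the form $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$ that does not depend on $k$.

**Theorem 1.1.** *For every $k\ge1$, every directed multigraph on $n$ nodes has a $k$-connectivity preserver with at most $kn\,\psi(n)$ edges. Such a preserver can be computed deterministically in polynomial time.*

In fact, every inclusion-minimal preserver satisfies this bound. Call an edge $e$ of $G$ *$k$-critical* if $G-e$ is not a $k$-connectivity preserver of $G$. Theorem 1.1 follows from the next statement.

**Theorem 1.2.** *Every directed multigraph on $n$ nodes has at most $kn\,\psi(n)$ edges that are $k$-critical.*

| Setting | Number of edges | Reference |
|---|---|---|
| undirected | $O(kn)$ | [NI92] |
| directed, $k=2$ | $O(n)$ | [GILP16] |
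| directed | $O(k4^kn\log n)$ | [HSW25] |
| directed | $O(\sqrt k\,n^{3/2})$ | [HSW25] |
| directed | $k\cdot n^{1+o(1)}$ | **Theorem 1.1** |
| directed, lower bound | $kn$ | folklore |

*Table 1: Bounds on the size of $k$-connectivity preservers.*

The improvement is polynomial in $n$ whenever $\log n\le k\le n^{1-\varepsilon}$. We do not reach $O(kn)$, and for very small $k$, such as constant $k$, the first bound of [HSW25] remains better.

### 1.2 Other Results

Theorem 1.2 also bounds the minimal solutions of directed network design problems with symmetric requirements. Symmetry is necessary here, as the bipartite example above shows.

**Corollary 1.3.** *Let $r(u,v)=r(v,u)\le k$ be integer requirements. Every edge-minimal directed graph with $\phi(u,v)\ge r(u,v)$ for all $u\ne v$ has at most $kn\,\psi(n)$ edges.*

Next, define $\kappa(s,t)$ in the same way as $\lambda(s,t)$, but with paths that share neither edges nor inner nodes.

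**Theorem 1.4.** *Every directed graph $G$ has a spanning subgraph $H$ with at most $k^3n\,\psi(n)$ edges such that $\min\{\kappa_H(s,t),k\}=\min\{\kappa_G(s,t),k\}$ for all $s\ne t$. It can be computed deterministically in polynomial time.*

### 1.3 Technical Overview

**The recursion in [Tra23].** Building on Abboud, Krauthgamer and Trabelsi [AKT20], Trabelsi computes all vertex-connectivities of an undirected graph as follows. A random pivot is chosen, the nodes are grouped by their minimum cuts to the pivot, and each group becomes a smaller instance. Nothing is contracted, so all cuts are taken in the input graph.

Because vertex-cuts do not uncross, the grouping is wrong for some pairs. The key idea is that the number of these exceptions at a node is bounded by the size of a single cut. They can therefore be handled directly and charged to that node.

We use this scheme to count critical edges, although we use no theorem of [Tra23]. Each critical edge involves three objects: its tail, its head, and a pair of nodes that needs it, which we call its *demand*. We group nodes and demands into smaller instances. An edge is an exception if its three objects do not stay together.

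**Barriers in the directed setting.** There are three obstacles.

1. A single pivot $p$ need not make progress, since the relevant cut of every node could be $V\setminus\{p\}$.
2. The cuts to a pivot can overlap heavily, so one node may be the head of critical edges from many groups.
3. A set with few outgoing edges may contain the sink of a demand but not its source. The flow of that demand can then enter the set through any of its incoming edges, whose number is unbounded.

**Overcoming the barriers.** For the first obstacle, we replace the pivot by a *pivot set* that no small cut divides into two large parts. Such unbreakable sets are also used in [HSW25], and orienting cuts towards them is the idea behind tangles [RS91]. Each node in the small side of a small cut then has a canonical minimum cut to the pivot set. Consider the critical edges whose own cuts have a small source side. Except for $k$ edges per node, the tail and the demand of such an edge have the *same* canonical cut. The other edges are treated in the reversed graph.

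For the second obstacle, we compare only cuts that serve a similar number of demands. A flow that moves into an overlapping cut must leave that cut through one of its at most $k$ outgoing edges. On average, each demand then has only $O(k)$ exceptions.

The third obstacle arises when we split an instance in order to find pivot sets. We always split along a smallest suitable cut, and we pass through the split only demands whose connectivity is at least the size of that cut. If such a demand is separated backwards, then its *return* flow saturates the cut, and this allows us to uncross.

Each round shrinks the instances by a factor $\Theta(B)$, creates $O(k(B+\log n))$ exceptions per object, and copies each object $O(\log^2n)$ times. Optimizing $B$ gives the factor $\psi(n)$.

### 1.4 Preliminaries

**General notations.** Let $G=(V,E)$ be a directed multigraph without loops. Logarithms are in base 2. For $X\subseteq V$, let $\delta(X)$ be the set of edges leaving $X$, and let $d(X)=|\delta(X)|$. The function $d$ is submodular:
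$$d(X\cap Y)+d(X\cup Y)\le d(X)+d(Y).$$
An *$(S,T)$-cut* is a set $X$ with $S\subseteq X\subseteq V\setminus T$. It is *minimum* if it minimizes $d(X)$. By Menger's theorem,
$$d(X)\ge\lambda(s,t)\quad\text{whenever $X$ contains exactly one of $s,t$.}\tag{1.1}$$

By *reversal* we mean reversing all edges, complementing all cuts, and exchanging sources with sinks. This preserves cut values and exchanges heads with tails.

**Exceptions at a single node.** The next lemma is a standard closest-cut argument, in the spirit of [Lov73].

**Lemma 1.5.** *Let $Y\subseteq V$.*

1. *For each $a\in Y$, at most $d(Y)$ edges with tail $a$ leave a minimum $(S,T)$-cut for some $S,T$ with $T\cap Y=\emptyset$.*
2. *For each $b\notin Y$, at most $d(Y)$ edges with head $b$ leave a minimum $(S,T)$-cut for some $S,T$ with $S\subseteq Y$.*

*In both items, $S$, $T$ and the cut may depend on the edge.*

*Proof.* Let $Y'$ be an inclusion-minimal subset of $Y$ with $a\in Y'$ and $d(Y')\le d(Y)$. Suppose that an edge $e$ with tail $a$ leaves a minimum $(S,T)$-cut $X$, where $T\cap Y=\emptyset$. Then $X\cup Y'$ is an $(S,T)$-cut, so $d(X\cup Y')\ge d(X)$. Submodularity gives $d(X\cap Y')\le d(Y')$.

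Since $a\in X\cap Y'$, the minimality of $Y'$ implies $Y'\subseteq X$. The head of $e$ is outside $X$, so $e\in\delta(Y')$. This proves the first item, and the second follows by reversal. ∎

**Demands.** The reduction to $O(n)$ pairs below is the classical spanning tree argument of Gomory and Hu [GH61].

**Lemma 1.6.** *There is a set $D$ of at most $2(n-1)$ ordered pairs with the following property. For every $k$-critical edge $e$, there are $(s,t)\in D$ and an $(s,t)$-cut $X$ such that $e\in\delta(X)$ and $d(X)=\lambda(s,t)\le k$.*

*Proof.* Take a maximum spanning tree of the complete graph on $V$ with weights $\lambda$, and let $D$ contain both orientations of its edges.

If $e$ is $k$-critical, then there are nodes $u,v$ and a $(u,v)$-cut $X$ with fewer than $\min\{\lambda(u,v),k\}$ outgoing edges in $G-e$. By (1.1), $e\in\delta(X)$ and $d(X)=\lambda(u,v)\le k$. The tree path from $u$ to $v$ has an edge $(s,t)$ with $s\in X$ and $t\notin X$. Since the tree is maximum, $\lambda(s,t)\ge\lambda(u,v)=d(X)$. Equality follows from (1.1). ∎

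We call the members of $D$ *demands*. For every $k$-critical edge $e$, fix one demand and one cut $X_e$ as in Lemma 1.6, and let $\lambda(e)=d(X_e)$ be the *level* of $e$. Note that $X_e$ is a minimum $(s,t)$-cut for the demand $(s,t)$ of $e$.

For every demand $(s,t)$, fix $\lambda(s,t)$ edge-disjoint paths from $s$ to $t$, and call them the *flow* of the demand. If $(s,t)$ is the demand of $e$, then these paths use all edges of $\delta(X_e)$. Hence every $k$-critical edge lies on the flow of its demand.

## 2 Counting the Critical Edges

In this section we prove Theorem 1.2.

An *element* is a node or a demand, so there are fewer than $3n$ elements. A node is *located* at itself, and a demand is located at its source. An *instance* is a set $\Pi$ of elements. For $Y\subseteq V$, let $\Pi[Y]$ be the set of elements of $\Pi$ located in $Y$.

Let $F(\Pi)$ be the set of $k$-critical edges whose tail, head and demand all belong to $\Pi$. Cuts and flows always refer to the whole graph $G$.

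For real $x>0$, let $f(x)$ be the least nonnegative number such that
$$|F(\Pi)|\le k\,|\Pi|\,f(x)\qquad\text{for every instance with }|\Pi|\le x.$$
The function $f$ is nondecreasing, and $f(x)=0$ for $x<3$. Put $L=1+\log(3n)$.

We need two lemmas. The first bounds the loss from splitting an instance along one cut.

**Lemma 2.1 (Splitting).** *Let $\Pi$ be an instance, and let $Y\subseteq V$ satisfy $d(Y)\le k$. At most $6k|\Pi|$ edges $e\in F(\Pi)$ with $\lambda(e)\ge d(Y)$ lie outside $F(\Pi[Y])\cup F(\Pi[V\setminus Y])$.*

The second handles edges whose level is too low for any useful split. Given a threshold $\tau>0$, say that $Y$ *breaks* $\Pi$ if both $\Pi[Y]$ and $\Pi[V\setminus Y]$ have at least $\tau$ elements. Let $\beta(\Pi)$ be the least value of $d(Y)$ over the sets $Y$ that break $\Pi$ and have $d(Y)\le k$. If there is no such set, let $\beta(\Pi)=k+1$. A set that breaks a subset of $\Pi$ also breaks $\Pi$, so
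$$\Pi'\subseteq\Pi\quad\Longrightarrow\quad\beta(\Pi')\ge\beta(\Pi).\tag{2.1}$$

**Lemma 2.2 (Pivoting).** *Let $\Pi_0\supseteq\Pi_1\supseteq\dots\supseteq\Pi_q$ be instances with $|\Pi_q|\ge3\tau$. The number of edges $e$ such that $e\in F(\Pi_h)$ and $\lambda(e)<\beta(\Pi_h)$ for some $h$ is at most*
$$2k\,|\Pi_0|\,\bigl(3+Lf(\tau)\bigr).$$

We first derive the theorem from these lemmas.

*Proof of Theorem 1.2.* Fix $B>3$. Let $\Pi$ be an instance with $N\ge1$ elements, and put $\tau=N/B$. Call an instance *large* if it has at least $3\tau$ elements.

**The splitting tree.** We build a binary tree of instances with root $\Pi$. If an instance $\Pi'$ is large and $\beta(\Pi')\le k$, choose a set $Y$ that breaks it with $d(Y)=\beta(\Pi')$, and give it the children $\Pi'[Y]$ and $\Pi'[V\setminus Y]$. Otherwise $\Pi'$ is a leaf. The leaves are disjoint and have at least $\tau$ elements each, so there are fewer than $B$ splits.

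Send each edge $e\in F(\Pi)$ down the tree. When $e$ reaches $\Pi'$, one of the following happens.

1. If $\Pi'$ is not large, then $e$ stops.
2. If $\Pi'$ is large and $\lambda(e)<\beta(\Pi')$, then $e$ stops.
3. Otherwise $\beta(\Pi')\le\lambda(e)\le k$, so $\Pi'$ has children. The edge moves to a child $\Pi''$ with $e\in F(\Pi'')$. If there is no such child, the edge is *lost*.

By Lemma 2.1, at most $6kNB$ edges are lost. The instances in case 1 are disjoint leaves, so at most $kNf(3\tau)$ edges stop in that case.

**Edges that stop in case 2.** Partition the large instances into heavy paths [ST83]: an instance is followed by its larger child, with ties broken arbitrarily, provided that this child is large. Each path begins at the root or at an instance with at most half the elements of its parent. Hence each element belongs to the first instance of at most $L$ paths. Applying Lemma 2.2 to every path shows that at most $2kNL(3+Lf(\tau))$ edges stop in case 2.

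**The recurrence.** Adding the three bounds and using the monotonicity of $f$, we get
$$f(x)\le 6B+6L+3L^2f(3x/B).$$
Write $B=3\cdot2^b$ and start from $x=3n$. After $\lfloor(\log n)/b\rfloor+1$ steps the argument is below 3, where $f$ vanishes. Therefore
$$f(3n)\le 2\,(6B+6L)\,(3L^2)^{(\log n)/b}.$$
For $n\ge4$, choosing $b=\sqrt{\log n\log\log n}$ gives $f(3n)=2^{O(\sqrt{\log n\log\log n})}$. For smaller $n$, choosing $b=1$ gives a constant. The instance of all elements accounts for every $k$-critical edge, so there are at most $3knf(3n)$ such edges. ∎

### 2.1 Splitting Along a Small Cut

*Proof of Lemma 2.1.* Put $\ell=d(Y)$, and assume that $\Pi$ is nonempty. Let $e=(a,b)$ be an edge counted by the lemma, and let $(s,t)$ be its demand. Then $a$, $b$ and $s$ are not all on the same side of $Y$. This leaves five cases.

1. *$a\in Y$ and $b\notin Y$.* There are at most $k$ such edges in total.
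2. *$a\notin Y$ and $b\in Y$.* A path enters $Y$ at most once more than it leaves $Y$. The flow of $(s,t)$ therefore enters $Y$ at most $\ell+\lambda(s,t)\le2k$ times. This gives at most $2k$ edges per demand.
3. *$a,b\notin Y$ and $s\in Y$.* Lemma 1.5(2) gives at most $k$ edges per head.
4. *$a,b\in Y$ and $s,t\notin Y$.* Lemma 1.5(1) gives at most $k$ edges per tail.
5. *$a,b,t\in Y$ and $s\notin Y$.*

Let $F^*$ be the set of edges in case 5. By (1.1), each of them has level at most $\ell$, and hence exactly $\ell$.

Set aside every edge of $F^*$ whose tail has at most $\ell$ outgoing edges in $F^*$, or whose head has at most $\ell$ incoming edges in $F^*$. These account for at most $2k$ edges per node. Let $e=(a,b)$ be any other edge of $F^*$, and put $X=X_e$. Thus $a\in X$, $b\notin X$ and $d(X)=\ell$.

Apply Lemma 1.5(1) to the set $X$. Since more than $\ell$ edges of $F^*$ have tail $a$, one of them has a demand $(s',t')$ with $t'\in X$. That edge is in case 5, so $t'\in Y$ and $s'\notin Y$. Hence $X\cap Y$ is a $(t',s')$-cut, and
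$$d(X\cap Y)\ge\lambda(s',t')=\ell.$$

Now apply Lemma 1.5(2) to $X$. Some edge of $F^*$ with head $b$ has a demand $(s'',t'')$ with $s''\notin X$. Since $t''\in Y$ and $s''\notin Y$, the set $X\cup Y$ is a $(t'',s'')$-cut, and
$$d(X\cup Y)\ge\lambda(s'',t'')=\ell.$$

By submodularity the two left-hand sides sum to at most $2\ell$, so $d(X\cap Y)=\ell$. Thus $X\cap Y$ is a *minimum* $(t',s')$-cut. The edge $e$ leaves this cut, and its sink $s'$ is outside $Y$. By Lemma 1.5(1), applied to $Y$, there are at most $k$ such edges $e$ per tail.

In total we have counted $k$ edges, plus $2k$ per demand of $\Pi$, plus $5k$ per node of $\Pi$. This is at most $6k|\Pi|$. ∎

### 2.2 Grouping by Minimum Cuts to a Pivot Set

*Proof of Lemma 2.2.* The pivot set is $\Pi_q$. Put $\beta=\beta(\Pi_q)$, and call $X\subseteq V$ *light* if
$$d(X)<\beta\qquad\text{and}\qquad|\Pi_q[X]|<\tau.$$
Every light set has $d(X)\le k$.

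Let $e$ be an edge counted by the lemma. By (2.1) we have $d(X_e)<\beta$, so $X_e$ does not break $\Pi_q$. Hence either $X_e$ is light, or $V\setminus X_e$ is light in the reversed graph.

We show that at most $k|\Pi_0|(3+Lf(\tau))$ edges are of the first kind. The argument uses only that each demand is located at one of its two endpoints. Reversal, with the locations kept fixed, changes neither $F(\cdot)$ nor $\beta(\cdot)$. The same bound therefore holds for the second kind. From now on, $X_e$ is light for every edge that we count.

**Canonical cuts.** For a node $v$ that lies in some light set, let $\mu(v)$ be the least value of $d$ on a light set containing $v$. Fix an inclusion-maximal light set $M_v\ni v$ with $d(M_v)=\mu(v)$. Observe that
$$d(W)\ge\mu(v)\quad\text{whenever $v\in W$ and $W$ is a subset of a light set.}\tag{2.2}$$
Otherwise $W$ would itself be light, contradicting the definition of $\mu(v)$.

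**Claim 2.3.**

1. *If $X$ is light and $d(X\cap M_v)\ge d(X)$, then $X\subseteq M_v$.*
2. *If $w\in M_v$, then $M_w\subseteq M_v$ and $\mu(w)\le\mu(v)$.*

*Proof.* For the first item, submodularity gives $d(X\cup M_v)\le\mu(v)<\beta$, so $X\cup M_v$ does not break $\Pi_q$. Fewer than $2\tau$ elements of $\Pi_q$ are located in this union, so more than $\tau$ are located outside it. The union is therefore light. It contains $v$, so its value is exactly $\mu(v)$, and by maximality it equals $M_v$.

For the second item, (2.2) gives $d(M_w\cap M_v)\ge\mu(w)=d(M_w)$, so the first item applies with $X=M_w$. The inequality $\mu(w)\le\mu(v)$ holds because $M_v$ is a light set containing $w$. ∎

**Keeping tails with their demands.** Let $e=(a,b)$ be one of our edges, with demand $(s,t)$. The set $X_e\cap M_s$ is an $(s,t)$-cut, so its value is at least $d(X_e)$. Claim 2.3 then gives
$$a\in X_e\subseteq M_s,\qquad M_a\subseteq M_s.$$
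We also have $\mu(s)\le\lambda(e)$, because $X_e$ is light and contains $s$.

Call $e$ *exceptional* if $t\notin M_a$ or $\mu(s)=\lambda(e)$, and *regular* otherwise.

**Claim 2.4.** *Every node is the tail of at most $k$ exceptional edges. Every regular edge satisfies $M_a=M_s=M_t$.*

*Proof.* If $t\notin M_a$, then $X_e$ is a minimum $(s,t)$-cut whose sink is outside $M_a$. If $\mu(s)=\lambda(e)$, then (2.2) shows that $X_e$ is a minimum $(\{s\},V\setminus M_s)$-cut, and $V\setminus M_s$ is disjoint from $M_a$. Lemma 1.5(1) with $Y=M_a$ covers both cases at once. So at most $d(M_a)\le k$ exceptional edges have tail $a$.

Now let $e$ be regular. Then $t\in M_a\subseteq M_s$. Both $M_a$ and $M_t$ contain $t$, and by Claim 2.3(2) both have value at most $\mu(s)<\lambda(s,t)$. By (1.1), both contain $s$. Claim 2.3(2) now gives inclusions in both directions, so $M_a=M_s=M_t$. ∎

Call this common set the *type* of the regular edge and of its demand. A demand has at most one type. The *weight* $w(M)$ of a type $M$ is the number of demands of type $M$. All these demands belong to $\Pi_0$.

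**Keeping heads with their demands.** Partition the types into at most $L$ classes, where class $g$ consists of the types with $2^g\le w(M)<2^{g+1}$. Fix a class, list its types $M^1,\dots,M^p$ in nondecreasing order of cardinality, and define the disjoint sets
$$Z^i=M^i\setminus(M^1\cup\dots\cup M^{i-1}).$$

Every node $v$ with $M_v=M^i$ lies in $Z^i$. Indeed, if $v\in M^j$ for some $j<i$, then Claim 2.3(2) gives $M^i\subseteq M^j$. This is impossible, since the two sets are distinct and $|M^j|\le|M^i|$. By Claim 2.4, the set $Z^i$ thus contains the tail of every regular edge of type $M^i$, and both endpoints of its demand.

**Claim 2.5.** *Summed over all $i$, at most $3k\sum_iw(M^i)$ regular edges of type $M^i$ have their head outside $Z^i$.*

*Proof.* Let $c_i$ be the number of edges in $\delta(M^1)\cup\dots\cup\delta(M^p)$ whose head is in $Z^i$. Since the sets $Z^i$ are disjoint, $\sum_ic_i\le kp$.

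Fix a demand of type $M^i$. The edges that we count for it lie on its flow and leave $Z^i$. Both endpoints of the demand are in $Z^i$, so the flow leaves $Z^i$ exactly as often as it enters $Z^i$. Consider a flow edge $(x,y)$ that enters $Z^i$.

- If $x\notin M^i$, then the edge enters $M^i$. The flow enters $M^i$ as often as it leaves $M^i$, which is at most $d(M^i)\le k$ times.
- Otherwise $x\in M^j$ for some $j<i$, while $y\notin M^j$. The edge is then counted by $c_i$.

So the demand contributes at most $k+c_i$ edges. The total is at most
$$\sum_i w(M^i)(k+c_i)\le k\sum_iw(M^i)+2^{g+1}kp\le3k\sum_iw(M^i),$$
where the last step uses $\sum_iw(M^i)\ge2^gp$. ∎

Over all classes, Claims 2.4 and 2.5 account for at most $k$ edges per node of $\Pi_0$ and $3k$ edges per demand of $\Pi_0$. This is at most $3k|\Pi_0|$ edges.

**The smaller instances.** It remains to count the regular edges of type $M^i$ with both ends in $Z^i$. Let $h$ be the least index such that some regular edge $e$ of type $M^i$ has $e\in F(\Pi_h)$ and $\lambda(e)<\beta(\Pi_h)$. Since the instances are nested, all regular edges of type $M^i$ belong to $F(\Pi_h)$.

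We have $d(M^i)<\lambda(e)<\beta(\Pi_h)$, so $M^i$ does not break $\Pi_h$. As $M^i$ is light, more than $2\tau$ elements of $\Pi_q\subseteq\Pi_h$ are located outside it. It follows that $|\Pi_h[M^i]|<\tau$.

Let $\Gamma^i$ consist of the nodes of $\Pi_h$ that lie in $Z^i$, together with the demands of type $M^i$. Then $\Gamma^i\subseteq\Pi_h[M^i]$, so $|\Gamma^i|<\tau$. Every remaining edge of type $M^i$ belongs to $F(\Gamma^i)$.

Within one class, the instances $\Gamma^i$ are disjoint subsets of $\Pi_0$. They therefore contribute at most
$$\sum_i k\,|\Gamma^i|\,f(\tau)\le k\,|\Pi_0|\,f(\tau)$$
edges. There are at most $L$ classes, so the number of edges with $X_e$ light is at most $k|\Pi_0|(3+Lf(\tau))$. This completes the proof of Lemma 2.2. ∎

## 3 From Critical Edges to Preservers

### 3.1 Edge-Connectivity

*Proof of Theorem 1.1.* Start with $H=G$ and scan the edges once. Delete an edge whenever the result is still a $k$-connectivity preserver of $G$. Each test takes $O(n^2)$ maximum flow computations.

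An edge that cannot be deleted when it is scanned cannot be deleted later either, because deletions never increase connectivity. Hence every edge of the final graph $H$ is $k$-critical in $H$. Theorem 1.2, applied to $H$, gives the bound. ∎

*Proof of Corollary 1.3.* Since the requirements are symmetric, they hold exactly when $\lambda(u,v)\ge r(u,v)$ for all pairs. In an edge-minimal solution, deleting any edge brings some $\lambda(u,v)$ below $r(u,v)\le k$. So every edge is $k$-critical, and Theorem 1.2 applies. ∎

### 3.2 Vertex-Connectivity

We use the terminal sampling of Chuzhoy and Khanna [CK12]. As in Bodwin and Patel [BP19], the sampling appears only in the analysis, and it has to avoid only one witness for each edge.

*Proof of Theorem 1.4.* Compute an inclusion-minimal subgraph $H$ with the required property by greedy deletion, as above.

Let $e$ be an edge of $H$. By minimality, there are nodes $s,t$ with $\ell:=\kappa_H(s,t)\le k$ such that the maximum number of internally disjoint paths from $s$ to $t$ in $H-e$ is $\ell-1$. By Menger's theorem, there is a set $C$ of $\ell-1$ edges and nodes, not containing $s$ or $t$, that meets every path from $s$ to $t$ in $H-e$.

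Put each node in a set $T$ independently with probability $1/(k+1)$. Form $H_T$ by replacing every node $v\notin T$ with a single edge $(v^-,v^+)$. The incoming edges of $v$ now enter $v^-$, and its outgoing edges leave $v^+$.

With probability at least
$$\frac1{(k+1)^2}\Bigl(1-\frac1{k+1}\Bigr)^{k-1}\ge\frac1{3(k+1)^2},$$
the set $T$ contains $s$ and $t$ and no node of $C$. In this event $\lambda_{H_T}(s,t)\ge\ell$, while $C$ corresponds to $\ell-1$ edges that meet every path from $s$ to $t$ in $H_T-e$. Thus $e$ is $k$-critical in $H_T$.

The graph $H_T$ has at most $2n$ nodes. By linearity of expectation and Theorem 1.2,
$$|E(H)|\le3(k+1)^2\cdot2kn\,\psi(2n),$$
which has the claimed form. ∎

## 4 Open Problems

1. Is the number of $k$-critical edges $O(kn)$, or at least $kn\cdot\mathrm{polylog}(n)$? Our recursion copies each element at least twice per round, once for each direction, so a polylogarithmic bound seems to require a different argument.
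2. Can a preserver of size $kn^{1+o(1)}$ be computed in almost-linear time? In undirected graphs, linear time suffices [NI92].
3. Can the factor $k^3$ in Theorem 1.4 be reduced to $k$?

## References

- **[AKT20]** A. Abboud, R. Krauthgamer and O. Trabelsi. Cut-equivalent trees are optimal for min-cut queries. FOCS 2020.
- **[BCR18]** S. Baswana, K. Choudhary and L. Roditty. Fault-tolerant subgraph for single-source reachability: general and optimal. *SIAM J. Comput.*, 2018.
- **[BP19]** G. Bodwin and S. Patel. A trivial yet optimal solution to vertex fault tolerant spanners. PODC 2019.
- **[CC20]** D. Chakraborty and K. Choudhary. New extremal bounds for reachability and strong-connectivity preservers under failures. ICALP 2020.
- **[CK12]** J. Chuzhoy and S. Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. *Theory of Computing*, 2012. arXiv:0812.4442.
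- **[Edm73]** J. Edmonds. Edge-disjoint branchings. In *Combinatorial Algorithms*, 1973.
- **[GH61]** R. E. Gomory and T. C. Hu. Multi-terminal network flows. *J. SIAM*, 1961.
- **[GILP16]** L. Georgiadis, G. F. Italiano, L. Laura and N. Parotsidis. 2-edge connectivity in directed graphs. *ACM Trans. Algorithms*, 2016.
- **[HSW25]** G. Hoppenworth, T. Saranurak and B. Wang. Near-optimal fault-tolerant strong connectivity preservers. FOCS 2025.
- **[Lov73]** L. Lovász. Connectivity in digraphs. *J. Combin. Theory Ser. B*, 1973.
- **[NI92]** H. Nagamochi and T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. *Algorithmica*, 1992.
- **[RS91]** N. Robertson and P. D. Seymour. Graph minors. X. Obstructions to tree-decomposition. *J. Combin. Theory Ser. B*, 1991.
- **[ST83]** D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
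- **[Tra23]** O. Trabelsi. (Almost) ruling out SETH lower bounds for All-Pairs Max-Flow. arXiv:2304.04667, 2023.
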